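\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\CM}{\mathcal M}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CV}{\mathcal V}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\FM}{\mathfrak M}
\newcommand{\IP}{\mathbb P}
\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IK}{\mathbb K}
\newcommand{\bS}{\overline S}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Sk}{\operatorname{Sk}}

\title{Simultaneous Degenerations and Metric Compactification of Calabi--Yau Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

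\begin{document}

\begin{abstract}
We compactify the space of unit-diameter Ricci-flat K\"ahler metrics on a family of Calabi--Yau manifolds of any dimension. The complex structure varies over an algebraic base, the K\"ahler class varies in a polyhedral cone of semiample classes, and the two may degenerate together at arbitrary relative speeds. The geometric realization map extends continuously, in the measured Gromov--Hausdorff topology, to an explicit finite-dimensional compactification. For the quintic, Schoen's threefold and Enriques surfaces, among others, this accounts for every limit of Ricci-flat K\"ahler metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Odaka and Oshima \cite{OO} proposed that Gromov--Hausdorff (GH) limits of Ricci-flat K\"ahler metrics are parametrized continuously by a compactification of Satake or Morgan--Shalen type. Ouyang and Tian \cite{OT} proved this for K3 surfaces, and Ouyang \cite{Ou} for Enriques surfaces. Both works use a locally symmetric moduli space and the theory of collapse in real dimension four.

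In higher dimensions two kinds of degeneration have been studied separately. One fixes the complex structure and shrinks the fibres of a fibration \cite{GW,GTZ,STZ}. The other fixes a polarization and degenerates the complex structure. Here metric convergence was conjectured in \cite{KS,GW}; see \cite{LT} for the diameter and \cite{Li1,Li2} for the potentials. A compactification of all the metrics must also treat both degenerations at once. This gives new limits: the three-dimensional limits of Enriques surfaces in \cite{Ou} arise only in this way.

In this paper we treat simultaneous degenerations in every dimension. A \emph{Calabi--Yau manifold} is a connected smooth complex projective variety with torsion canonical bundle. Let $\CX\to S$ be a smooth projective family of Calabi--Yau $n$-folds over an irreducible quasi-projective base. By \cite{ALT}, after shrinking $S$ and passing to a finite cover, it extends to a projective \emph{semistable} morphism $\CY\to\bS$. This means that $\CY$ and $\bS$ are smooth and projective, $D=\bS\setminus S=\sum D_i$ and its preimage $\CY_D$ have simple normal crossings, and in local coordinates
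\begin{equation}\label{eq:ss}
t_i=\prod_{l\in P_i}z_l,\qquad D_i=\{t_i=0\},
\end{equation}
where the sets $P_i$ are disjoint and the other coordinates of $\bS$ pull back to other coordinates of $\CY$. We fix such an extension.

Let $L_1,\dots,L_r$ be relatively semiample line bundles on $\CX$ with relatively ample sum. We discard any that are numerically trivial on the fibres. Set
\[
\CM=S\times(\IR_{>0}^r/\IR_{>0}).
\]
By Yau's theorem \cite{Yau}, a point $(s,b)$ determines a Ricci-flat metric on $X_s$ in the class $\sum b_jc_1(L_j)$. Normalizing the diameter and the measure gives the geometric realization map
\[
\Phi:\CM\longrightarrow\FM .
\]
Here $\FM$ is the measured GH closure of the closed $2n$-manifolds with unit diameter and nonnegative Ricci curvature. It is compact and metrizable.

Put $\ell_0=1$ and $\ell_i=-\log\|1_{D_i}\|$, for smooth metrics on $\mathcal O(D_i)$ with $\ell_i\geq1$. Define $\overline\CM$ as the closure of $\CM$ under the embedding
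\[
(s,b)\longmapsto\Bigl(s,\Bigl(\frac{b_j\ell_i(s)}{b_{j'}\ell_{i'}(s)}\Bigr)_{i,i',j,j'}\Bigr)
\in\bS\times\prod_{i,i',j,j'}[0,\infty].
\]

\begin{theorem}\label{thm:main}
The map $\Phi$ extends to a continuous map
\[
\overline\Phi:\overline\CM\longrightarrow\FM,
\]
whose image is the set of all limits of the metrics parametrized by $\CM$. Moreover, every sequence has a subsequence along which the squared diameter, before rescaling, is comparable to one of the products $b_j\ell_i$.
\end{theorem}

Proposition~\ref{prop:diam} says which product occurs. The simplest simultaneous degeneration has one new continuous parameter.

\begin{corollary}\label{cor:one}
Let $X_t$, $t\to0$, be an algebraic one-parameter degeneration of Calabi--Yau manifolds, with $L_1$ relatively semiample and $L_2$ relatively ample. There is a continuous path $(Z_c)_{c\in[0,\infty]}$ in $\FM$ such that the normalized Ricci-flat metrics in $c_1(L_1)+\varepsilon c_1(L_2)$ converge to $Z_c$ whenever
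\[
t\to0,\qquad\varepsilon\to0,\qquad\varepsilon\log|t|^{-1}\to c.
\]
\end{corollary}

The parameter $c$ is needed. If $X_t$ is the product of a fixed elliptic curve $C$ and a Tate curve, and $L_1$ is pulled back from an ample bundle on $C$, then for finite $c$ the limit is, up to scale, the product of $C$ and a circle of length proportional to $\sqrt c$. The case $r=1$ of the theorem contains the convergence statement in the conjecture of \cite{KS,GW}.

\begin{corollary}\label{cor:all}
Consider an irreducible projective family of Calabi--Yau manifolds with $h^{2,0}=0$. Suppose that the ample cone of the geometric generic fibre is covered by the translates, under automorphisms, of a cone spanned by finitely many semiample classes. Then the measured GH compactification of the space of all unit-diameter Ricci-flat K\"ahler metrics on all members of the family is $\overline\Phi(\overline\CM)$, for a suitable $\CM$.
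\end{corollary}

The hypothesis is a form of the cone conjecture. It holds for smooth anticanonical hypersurfaces in Fano manifolds of dimension at least four \cite{Bor}, for Schoen's threefolds \cite{GM}, and for Enriques surfaces \cite{Nam}. Unlike \cite{Ou}, we do not list the limit spaces, and we do not claim that $\overline\Phi$ is injective.

The proof compares two Ricci-flat metrics without constructing either limit. The Monge--Amp\`ere energy determines the Green operator, so it suffices to carry plurisubharmonic (psh) functions from one manifold to the other with almost the same energy. In this way we show that one may enlarge the smallest K\"ahler parameter and decrease the largest logarithm, keeping their product fixed, without changing the limit. Together with two simpler operations, this reduces the number of scales in a degenerating sequence.

Several ideas come from earlier work. Uniform Bergman approximation of Calabi--Yau potentials, and its use with valuatively independent bases, are due to Y.~Li \cite{Li1,Li2}. Blum and Liu \cite{BL} proved that such bases exist. Our description of the volume form follows \cite{BJ}, and the comparison of manifolds through heat kernels goes back to \cite{KK}.

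Section~2 proves the comparison criterion and recalls the algebraic results we use. Section~3 proves that $\Phi$ is uniformly continuous and reduces to standard sequences. Section~4 estimates the diameter and the potentials. Section~5 establishes the three operations and proves the results above.

\section{Preliminaries}

Most objects depend on the index of a sequence, which we omit. We write $x\lesssim y$, $x\ll y$ and $x\asymp y$ for $x=O(y)$, $x=o(y)$ and $x\lesssim y\lesssim x$. The symbols $O_P$ and $o_P$ denote the same bounds in probability. We put $dd^c=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$.

\subsection{Green Operators}

Let $(X,\omega)$ be Ricci-flat, with diameter $R$ and normalized volume measure $\mu$. Let $G$ be the Green operator of $-\Delta$, where $\Delta=\operatorname{tr}_\omega dd^c$. The heat kernel, gradient and eigenvalue estimates for nonnegative Ricci curvature \cite{LY,SY} give $p_0>1$ and $C$, depending only on $n$, with
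\begin{equation}\label{eq:green}
G(x,y)\geq-CR^2,\quad\|G(x,\cdot)\|_{L^{p_0}}\leq CR^2,\quad|\nabla Gg|\leq CR\sup|g|,
\end{equation}
and $\sup_{|g|\leq1}\langle g,Gg\rangle\asymp R^2$. If $u$ is $\omega$-psh with mean zero, then $u=-G(\Delta u+n)$ and $\Delta u+n\geq0$. Hence
\begin{equation}\label{eq:psh}
\sup u+\|u\|_{L^{p_0}}\leq CR^2 .
\end{equation}

Let $g$ be smooth with mean zero and $|g|\leq1$. For $|\varepsilon|\leq\frac12$, solve $(\omega+dd^c\varphi_\varepsilon)^n=(1+\varepsilon g)\omega^n$ with mean zero. The arithmetic--geometric mean inequality gives $\Delta\varphi_\varepsilon-\varepsilon g\geq-C\varepsilon^2$. The left side has mean zero, so it is $O(\varepsilon^2)$ in $L^1$. Therefore
\begin{equation}\label{eq:lin}
\|\varphi_\varepsilon+\varepsilon Gg\|_{L^1}\leq C\varepsilon^2R^2 .
\end{equation}

Two sequences $X,X'$ are \emph{asymptotic} if the distance between their normalizations in $\FM$ tends to zero. A coupling is a probability measure $\mathbf P$ on $X\times X'$ with marginals $\mu,\mu'$. Through conditional expectation, $G$ and $G'$ act on $L^2(\mathbf P)$.

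\begin{lemma}\label{lem:green}
If $R\asymp R'$ and $\sup_{|g|\leq1}|\langle g,(G-G')g\rangle|=o(R^2)$ for some couplings, then $X$ and $X'$ are asymptotic.
\end{lemma}

\begin{proof}
Rescale so that $R=1$. By polarization, $G-G'\to0$ as an operator $L^\infty\to L^1$. By \eqref{eq:green} it is bounded from the dual of $L^{2p_0}$ to $L^{2p_0}$. Interpolation shows that $G-G'\to0$ on $L^2$.

By functional calculus, the difference of the heat operators tends to zero in norm at each time $t>0$. Their Hilbert--Schmidt norms are bounded, so by the semigroup property the difference of the kernels $p_t,p_t'$ tends to zero in $L^2(\mathbf P\otimes\mathbf P)$. The Li--Yau estimates bound $p_t$ below for fixed $t$, and give $-ct\log p_t\to d^2$ uniformly as $t\to0$, for a universal $c>0$. Thus $d(x,y)-d'(x',y')\to0$ in probability.

Pass to limits of the two spaces and of the couplings. The limit measures have full support. Hence the support of the limit coupling is the graph of a measure-preserving isometry.
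\end{proof}

For a K\"ahler form $\theta$ in $\alpha=[\omega]$ and a bounded $\theta$-psh function $u$, put $\theta_u=\theta+dd^cu$ and
\[
\MA(u)=\frac{\theta_u^n}{\alpha^n},\qquad
\CE(u)=\frac1{(n+1)\alpha^n}\sum_{i=0}^n\int u\,\theta_u^i\wedge\theta^{n-i}.
\]
The energy is increasing and concave:
\begin{equation}\label{eq:concave}
\CE(u)\leq\CE(v)+\int(u-v)\MA(v).
\end{equation}

\begin{lemma}\label{lem:energy}
Suppose that $R^2\asymp R'^2\asymp\rho$, and that $\omega=\theta_\varphi$ and $\omega'=\theta'_{\varphi'}$ with $|\varphi|,|\varphi'|\lesssim\rho$. Suppose that there are couplings with the following property. For all $A,\varepsilon>0$ and every sequence of $\theta$-psh functions with $|u|\leq A\rho$, there are bounded $\theta'$-psh functions $u'$ such that eventually
\begin{equation}\label{eq:transfer}
\int(u'-u)_+\,d\mathbf P\leq\varepsilon\rho,\qquad\CE'(u')\geq\CE(u)-\varepsilon\rho .
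\end{equation}
If this also holds with $X$ and $X'$ exchanged, then they are asymptotic.
\end{lemma}

\begin{proof}
Take any sequence of functions $g$ on $X\times X'$ with mean zero and $|g|\leq1$. For $|\tau|\leq\frac12$ put
\[
J(\tau)=\sup_u\Bigl(\CE(u)-\int u(1+\tau g)\,d\mathbf P\Bigr),
\]
and define $J'$ in the same way. Normalize $\sup u=0$. By \eqref{eq:psh}, replacing $u$ by $\max(u,-A\rho)$ lowers the functional by at most $CA^{1-p_0}\rho$. The hypothesis therefore gives $J(\tau)-J'(\tau)=o(\rho)$.

If the conditional expectation of $g$ on $X$ is smooth, the supremum is attained at $\varphi+\varphi_\tau$, and $dJ/d\tau=-\int(\varphi+\varphi_\tau)g$. By \eqref{eq:lin},
\[
J(\tau)+J(-\tau)-2J(0)=\tau^2\langle g,Gg\rangle+O(|\tau|^3\rho).
\]
This extends to all $g$ by approximation and \eqref{eq:psh}. Subtract the same formula for $J'$, take $\tau$ small, and apply Lemma~\ref{lem:green}.
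\end{proof}

\subsection{Log Canonical Centres and Skeleta}

Let $(V,\Delta_V)$ be log canonical (lc), and let $V\to Z$ be a contraction with $K_V+\Delta_V\sim_{\IQ,Z}0$. The images of lc centres of $V$ are called lc centres of $Z$. We use two facts \cite[4.40--4.42]{Ko1}, \cite[\S6.3]{Fu2}.
\begin{enumerate}
\item[(K1)] Suppose that $(V,\Delta_V)$ is dlt and $W$ is an lc centre of $Z$. Every lc centre whose image contains $W$ contains one that maps onto $W$. The minimal ones mapping onto $W$ have the same dimension.
\item[(K2)] An intersection of lc centres of $Z$ is a union of lc centres. Minimal lc centres are normal.
\end{enumerate}
They have the following consequence.
\begin{enumerate}
\item[(K3)] Let $Z_\eta$ be a connected fibre of a morphism from $Z$, and suppose that it is a union of lc centres. Let $v$ be an lc place of maximal rational rank among those centred over $\eta$. If the centre of $v$ is a component of $Z_\eta$, then it is the only lc centre in $Z_\eta$.
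\end{enumerate}
Indeed, on a dlt modification the centre of $v$ is minimal over $\eta$. By (K1) its image contains no smaller lc centre, and by (K2) it meets no other.

Let $F$ be a Calabi--Yau manifold over a discretely valued field. Its essential skeleton $\Sk(F)$ consists of the valuations on $F$ that minimize the weight of a pluricanonical form. It is a union of faces of the dual complex of any snc model \cite{MN}.

\begin{theorem}[{Blum--Liu \cite[Theorem 6.6]{BL}}]\label{thm:BL}
Suppose that the valuation ring is essentially of finite type over an algebraically closed field of characteristic zero. For $H$ ample on $F$, there is a basis $s_j$ of $H^0(F,H)$ such that
\[
v\Bigl(\sum c_js_j\Bigr)=\min_jv(c_js_j)
\]
for all scalars $c_j$ and all $v\in\Sk(F)$.
\end{theorem}

\section{Uniform Continuity on the Moduli Space}

This section reduces Theorem~\ref{thm:main} to sequences of a special form. Give $S$ a metric of Poincar\'e type along $D$, and give $\IR^r_{>0}$ the metric $\sum(db_j/b_j)^2$.

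\begin{proposition}\label{prop:uniform}
The map $\Phi$ is uniformly continuous on $S\times\IR_{>0}^r$. Points at bounded distance have comparable diameters $R$.
\end{proposition}

\begin{proof}
Along a path of unit speed, trivialize the family so that the derivative $\dot g$ of the metric is divergence-free. Its trace is then constant, so $\mu$ does not change. The Hermitian and anti-Hermitian parts of $\dot g$ are given by the harmonic representatives of $\dot\alpha$ and of the Kodaira--Spencer class \cite[Chapter 12]{Bes}.

The harmonic form $\eta$ in $b_jc_1(L_j)$ has constant trace in $[0,n]$, and
\[
\int|\eta|^2d\mu=(\operatorname{tr}\eta)^2-n(n-1)\frac{(b_jL_j)^2\alpha^{n-2}}{\alpha^n}\leq n^2 .
\]
The $L^2(\mu)$-norm of the Kodaira--Spencer class is its Weil--Petersson norm. This is the Hodge norm of the derivative of the line $H^{n,0}$, taken on the canonical cover, so it does not depend on $b$ \cite{Ti}. It is bounded by the Schwarz lemma for period maps \cite{GS}.

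Thus $\|\dot g\|_{L^2}\leq C$. For a fixed function $u$ with $|u|\leq1$, \eqref{eq:green} gives
\[
\Bigl|\frac d{d\tau}\langle u,Gu\rangle\Bigr|\leq C\int|\dot g|\,|\nabla Gu|^2d\mu\leq CR^2 .
\]
Since $\sup_{|u|\le 1}\langle u,Gu\rangle\asymp R^2$, Gr\"onwall's inequality proves the second assertion. Lemma~\ref{lem:green} then proves the first.
\end{proof}

\subsection{Models}

Write $K_\CY+\CY_D\sim_{\IQ,\bS}E$, where $E\geq0$ is supported on $\CY_D$ and omits a component over each $D_i$. A stratum of $\CY_D$ is \emph{essential} if it is not contained in $E$. The divisor $E$ is very exceptional, so a minimal model program contracts it \cite[Theorem 1.8]{Bir}. This gives a dlt pair, trivial over $\bS$ and crepant to $(\CY,\CY_D-E)$. Its lc places are the monomial valuations $v_\xi$, with $v_\xi(z_l)=\xi_l$, along essential strata.

Let $J_1,\dots,J_m$ be an ordered partition of $\{1,\dots,r\}$. Let $N_p$ be a positive integral combination of the $L_j$ with $j\in J_p$. Put $\CB_0=\bS$. For $p=1,\dots,m$ in turn, pass to a good minimal model for $N_p$ over $\CB_{p-1}$, and let $\CB_p$ be its ample model. These exist by \cite[Theorem 1.1]{HX}, since they exist over $S$. We obtain a crepant model $\CV$ and contractions
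\[
\CV\to\CB_m\to\dots\to\CB_1\to\CB_0=\bS,\qquad\CB_m|_S=\CX .
\]
Choose $H_p$ very ample on $\CB_p$ over $\bS$, equal over $S$ to a positive combination of $N_1,\dots,N_p$. Put $H_0=0$.

Each $\CB_p\to\bS$ is flat with reduced fibres. To see this, let $t_1,t_2,\dots$ be a full system of local coordinates adapted to $D$. The pair $(\CV,\sum\{t_i=0\})$ is lc. Hence $V_j=\{t_1=\dots=t_j=0\}$ is semi-log canonical, with no stratum in $\{t_{j+1}=0\}$ \cite[4.54--4.56]{Ko2}. By torsion-freeness \cite[Theorem 1.12]{Fu1}, $t_{j+1}$ is a nonzerodivisor on all direct images of $\mathcal O_{V_j}$ on $\CB_p$. Inductively, the $t_j$ form a regular sequence on $\CB_p$, and its fibre has the direct image of a reduced structure sheaf as its structure sheaf.

Fix a countable algebraically closed field $\Bbbk\subset\mathbb C$ over which the original data, and hence all these models, are defined.

\subsection{Standard Sequences}

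Take \'etale coordinates $(t_i,t')$ on $\bS$, defined over $\Bbbk$, where the $t_i$ cut out a stratum of $D$.

\begin{definition}
A sequence $(s,\alpha)$ is \emph{standard} if it has the following form.
\begin{enumerate}
\item The indices $i$ are partitioned into $I_1,\dots,I_q$, and
\[
t_i=c_i\tau_\kappa^{d_i}\ \ (i\in I_\kappa),\qquad\tau_\kappa=e^{-T_\kappa},\qquad T_1\gg\dots\gg T_q\gg T_{q+1}=1 .
\]
The $d_i$ are fixed positive integers. The numbers $c_i$ and the coordinates $t'$ are fixed and algebraically independent over $\Bbbk$.
\item For a fixed tower as above, $\alpha=\sum_pa_pH_p$ with $a_1\gg\dots\gg a_m>0$.
\end{enumerate}
We say that it has $q$ \emph{scales} and $m$ \emph{levels}.
\end{definition}

Suppose that $s$ and all the ratios $b_j/b_{j'}$ and $\ell_i/\ell_{i'}$ converge. Group together the comparable $b_j$, and the comparable unbounded $\ell_i$. Approximate the limiting ratios within each group by rational numbers, and the limit of $t'$ by generic values. This places the sequence eventually within any prescribed distance of a standard one. The same fixed data serve for any two sequences with the same limits.

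\section{Diameter and Potentials near the Boundary}

Fix a standard sequence, with $s\to o$. Write $X=X_s$ and $B_p=(\CB_p)_s$. Let $\theta_p$ be the Fubini--Study form of a fixed embedding by $H_p$ near $o$, and put $\theta=\sum a_p\theta_p$. Norms of sections refer to these metrics.

Let $S_\kappa$ be the stratum through $o$ cut out by the $t_i$ with $i\in I_1\cup\dots\cup I_\kappa$. We call $\CB_p$ \emph{good along $S_\kappa$} if exactly one of its lc centres maps onto $S_\kappa$. By convention it is good along $S_0=\bS$. The fibre over the generic point of $S_\kappa$, $\kappa\geq1$, is a union of lc centres. So in the good case it is normal and geometrically integral by (K2), and $\CB_{p-1}$ is also good.

Let $\kappa(p)$ be the least $\kappa$ for which $\CB_p$ is not good along $S_\kappa$, or $q+1$ if there is none. Set
\[
\rho=\max_p\,a_pT_{\kappa(p)} .
\]
We prove the following estimate in this section.

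\begin{proposition}\label{prop:diam}
We have $R^2\asymp\rho$. Every sequence of $\theta$-psh functions satisfies $\sup u\leq u+O_P(\rho)$. The Ricci-flat potential relative to $\theta$ has oscillation $O(\rho)$.
\end{proposition}

\subsection{The Volume Form}

Work in a chart \eqref{eq:ss} and put $\xi_l=-\log|z_l|$. Up to normalization and a continuous positive factor, $\mu$ is the logarithmic volume form of the fibre times $\prod|z_l|^{2e_l}$, where the $e_l$ are the coefficients of $E$.

An essential stratum over $S_q$ contributes mass comparable to $\prod T_\kappa^{n_\kappa}$, where $n_\kappa=\sum_{i\in I_\kappa}(|P_i|-1)$. By (K1) there is a nested chain of minimal essential strata over $S_1,\dots,S_q$. Its last member maximizes all the sums $n_1+\dots+n_\kappa$ at once. Call the strata with this property \emph{principal}. All other contributions are of lower order.

Thus, up to an error that is arbitrarily small in total variation, $\mu$ is carried by charts along principal strata. In each chart it is the product of three measures: normalized Lebesgue measure on the simplices $\sum_{l\in P_i}\xi_l=-\log|t_i|$, Haar measure on the angles, and a fixed absolutely continuous measure on the fibre of the stratum over $o$.

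In these charts every nonzero $g\in\Bbbk(\CY)$ satisfies
\begin{equation}\label{eq:trop}
\log|g|=-v_\xi(g)+O_P(1).
\end{equation}
Indeed, expand the numerator and denominator in the $z_l$. Only finitely many monomials can dominate. The ratio of two of them tends to $0$ or $\infty$ in probability, unless it is constant, equal to a monomial in the $c_i$. Terms with constant ratio do not cancel identically, because $(c,t')$ is generic.

Now let $\CB_p$ be good along $S_{\kappa-1}$, and pull it back to the polydisc with coordinates $\tau$. A fixed section $h$ of a multiple of $H_p$ is \emph{$\kappa$-admissible} if it does not vanish identically over $\{\tau_1=\dots=\tau_{\kappa-1}=0\}$. We normalize $|h|\leq1$ and put $\lambda_h=-\log|h|$. Fix a linear projection $\varpi:B_p\to\IP^e$ that is finite over a neighbourhood of $o$.

\begin{lemma}\label{lem:good}
In this situation the following hold.
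\begin{enumerate}
\item After removing a set of arbitrarily small $\mu$-measure, the image of $\mu$ on $\IP^e$ has density at most $e^{CT_\kappa}$.
\item For $\kappa$-admissible $h$, we have $\lambda_h=O_P(T_\kappa)$ and $\int_{B_p}\lambda_h\theta_p^e\lesssim T_\kappa$.
\item For large $k$ there are fixed sections $s_j$ of $kH_p+CH_{p-1}$ and a $\kappa$-admissible $h$ on $\CB_{p-1}$ with the following property. Let $\sigma$ be a section on $B_p$ of $kH_p+Q$, where $Q$ is any Hermitian line bundle on $B_{p-1}$. Then $h\sigma=\sum\sigma_js_j$ for sections $\sigma_j$ of $Q+C'H_{p-1}$ on $B_{p-1}$, and
\[
\log\max_j|\sigma_j|\leq\log|\sigma|+O_P(T_\kappa).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x_1,\dots,x_e$ be affine coordinates on $\IP^e$. Consider their Jacobian matrix with respect to the logarithmic vector fields along the fibres of \eqref{eq:ss}. If $\xi$ is a generic weight supported on the first $\kappa-1$ scales, the centre of $v_\xi$ on $\CB_p$ is the whole fibre over $S_{\kappa-1}$. The $x_i$ are then units whose residues are algebraically independent over $\Bbbk(S_{\kappa-1})$. Hence the least value of an $e\times e$ minor is zero. By continuity this holds for all weights supported on those scales.

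By \eqref{eq:trop}, the $x_i$ and the largest minor have size $e^{O_P(T_\kappa)}$. The map $x$ has bounded multiplicity on coordinate slices, so (1) follows by change of variables.

(2) The norm of $h$ under $\varpi$ is a polynomial of fixed degree. One of its coefficients is a holomorphic function of $\tau$ that is nonzero on $\{\tau_1=\dots=\tau_{\kappa-1}=0\}$. Its lexicographically leading monomial shows that it is at least $e^{-CT_\kappa}$. Cartan's estimate for small values of polynomials, with (1), gives the first bound. It also gives the integral bound for $\varpi^*\omega_{FS}$, which differs from $\theta_p$ by $dd^c$ of a bounded function.

(3) Near the generic point of the fibre of $\CB_{p-1}$ over $S_{\kappa-1}$, the map $\CB_p\to\CB_{p-1}$ is flat with geometrically integral fibres. Choose a basis $s_j$ of the direct image of $kH_p$ there, and let $h$ clear denominators. Enlarge its zero set so that these properties hold off $\{h=0\}$, and so that a fixed linear projection is finite on the fibres there.

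For $|c|=1$, the norm of $\sum c_js_j$ under this projection is a nonzero polynomial. By the {\L}ojasiewicz inequality its size is at least $C^{-1}|h|^C$. Discard the locus where $h$ or the Jacobians of the projections are smaller than $e^{-CT_\kappa}$; by (2) it has small probability. On the rest, Cartan's estimate and Fubini's theorem bound the volume of $\{|\sigma|<e^{-\Lambda T_\kappa}\max|\sigma_j|\}$ by $e^{(C-\Lambda/C)T_\kappa}$. Take $\Lambda$ large and apply (1).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:diam}}

There are three steps.

\smallskip\noindent1.
Let $u$ be a function on $B_p$ that is $C\sum_{i\leq p}a_i\theta_i$-psh, and put $T=T_{\kappa(p)}$. We construct a function $\hat u$ of the same kind on $B_{p-1}$ with
\[
\sup u\leq\sup\hat u+O(\rho),\qquad\hat u\leq u+O_P(\rho).
\]
Since $B_0$ is a point, iterating this proves $\sup u\leq u+O_P(\rho)$.

Up to $O(a_1)$, the maximum of $u$ over the fibres of $\varpi$ is $Ca_1\omega_{FS}$-psh. It therefore exceeds $\sup u-Ca_1$ on half the volume of $\IP^e$. Take $k$ large and $h$ as in Lemma~\ref{lem:good}(3). We can choose $x\in B_p$ such that $u(x)\geq\sup u-Ca_1$ and $\lambda_h(x)\lesssim T$, and such that $\varpi(x)$ is a regular value of $X\to\IP^e$ at which the image of $\mu$ has bounded density.

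Apply the Ohsawa--Takegoshi--Manivel theorem \cite{Dem} on $X$ to the preimage of $\varpi(x)$. Prescribe a constant section over $x$ and zero on the other components. We get a section $\sigma$ of $kH_p+\sum_{i<p}\lceil Ca_i/a_p\rceil H_i$ with
\[
|\sigma(x)|=e^{u(x)/a_p},\qquad\int|\sigma|^2e^{-2u/a_p}d\mu\leq C .
\]
It descends to $B_p$, and $a_p\log|\sigma|\leq u+O_P(a_p)$. By Lemma~\ref{lem:good}(3), $\hat u=a_p\log\max|\sigma_j|$ has the required properties.

\smallskip\noindent2.
Choose $g$ with $\langle g,Gg\rangle\asymp R^2$ and a small fixed $\varepsilon$. By \eqref{eq:psh} and \eqref{eq:lin}, $\varphi_\varepsilon/R^2$ has mean zero, is bounded in $L^{p_0}$, and does not tend to zero in $L^1$. But $\varphi_\varepsilon$ is a difference of $\theta$-psh functions, so it is within $O_P(\rho)$ of a constant. Hence $R^2\lesssim\rho$.

If $\omega=\theta_\varphi$, then $-\varphi$ is $\omega$-psh. Step~1 and \eqref{eq:psh} now bound the oscillation of $\varphi$ by $C\rho$.

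\smallskip\noindent3.
Put $\kappa=\kappa(p)$, and suppose that $R^2\ll a_pT_\kappa$ along a subsequence. For nonzero $g\in\Bbbk(\CB_p)$, a fixed multiple of $a_p\log|g|$ is a difference of $\omega$-psh functions. By \eqref{eq:psh}, $\log|g|$ is within $o_P(T_\kappa)$ of a constant. If $\kappa=q+1$, this contradicts Lemma~\ref{lem:good}(1).

Let $\kappa\leq q$. Choose a generic point in the simplices of a principal stratum. Its first $\kappa$ scales define a lexicographic order on monomials. Refine this to a total order, and let $v$ be the resulting monomial valuation. By \eqref{eq:trop}, the leading monomial of every $g\in\Bbbk(\CB_p)$ is a monomial in the $t_i$. Otherwise $\log|g|$ would fluctuate at scale at least $T_\kappa$.

The restriction of an Abhyankar valuation to a subfield is Abhyankar. So there are $v$-units $x_1,\dots,x_e\in\Bbbk(\CB_p)$ whose residues are algebraically independent over $\Bbbk(S_\kappa)$. The same holds for $v_\xi$, for all $\xi$ in a nonempty open convex cone $U$ of real weights along a minimal essential stratum over $S_\kappa$.

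Fix an integral weight on the $t_i$ in the image of $U$. On the corresponding slice of $U$, the restriction of $v_\xi$ to $\Bbbk(\bS)(x)$ is one Gauss valuation. It has finitely many extensions, so by continuity the restriction to $\Bbbk(\CB_p)$ is a single divisorial valuation $w$.

Work over the discrete valuation ring of the chosen weight. Extract a divisor $F$ given by a rational point of the slice, and pass to the ample model of $-F$ over $\CB_p$ \cite{HX}. On this model $w$ is a component of the special fibre. A generic point of the slice has maximal rational rank. By (K3), all lc places over the chosen weight restrict to $w$.

Each component of the fibre of $\CB_p$ over $S_\kappa$ is the centre of such a place. So this fibre is irreducible and is the centre of $w$. By continuity it is the centre of $v_\xi$ for every $\xi\in U$. A second use of (K3) shows that $\CB_p$ is good along $S_\kappa$, a contradiction. \qed

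\section{Gromov--Hausdorff Limits at the Boundary}

For a standard sequence write $a=a_m$ and $T=T_1$. We show that three changes of these two parameters preserve the limit.

\begin{theorem}\label{thm:moves}
Suppose that two standard sequences differ only in having parameters $(a,T)$ and $(a',T')$. They are asymptotic in each of the following cases:
\begin{enumerate}
\item[(I)] $T=T'$, and $aT,\ a'T\ll\rho$;
\item[(II)] $q\geq1$, and $aT=a'T'\asymp\rho$;
\item[(III)] $a=a'$, and $aT,\ aT'\gg\rho$.
\end{enumerate}
\end{theorem}

In each case $\rho\asymp\rho'$, and the hypotheses are symmetric. By Lemma~\ref{lem:energy} and Proposition~\ref{prop:diam}, we need only prove \eqref{eq:transfer}.

In cases (I) and (II), put $B=B_{m-1}$ and $a_*=a_{m-1}$, with $a_0=\infty$. In case (III), put $B=X$ and $a_*=a$. In (II) and (III) we have $a_*T\gg\rho$, so the family $\CB$ of the $B$ is good along $S_1$.

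Let $\theta_B$ be the part of $\theta$ that comes from $B$, and $\beta$ its class. Put $e=\dim B$ and $f=n-e$. In (I) and (II) write $H=H_m$. The direct image of $H^i$ is an effective cycle dominated by a multiple of $H_{m-1}^{i-f}$. Hence $\beta^{n-i}H^i=0$ for $i<f$, and
\begin{equation}\label{eq:int}
\beta^{n-i}(aH)^i\lesssim(a/a_*)^{i-f}\alpha^n\qquad(i\geq f).
\end{equation}

Let $h$ be a section on $\CB$ that is $1$-admissible in (I) and $2$-admissible in (II) and (III). If $v$ is $\theta$-psh and $|v|\lesssim\rho$, then
\begin{equation}\label{eq:cln}
\int\lambda_h\MA(v)\lesssim\rho/a_*+
\begin{cases}T&\text{in (I)},\\T_2&\text{in (II), (III)}.\end{cases}
\end{equation}
For $v=0$ this follows from Lemma~\ref{lem:good}(2) and \eqref{eq:int}. Since $-a_*\lambda_h$ is $C\theta$-psh, integration by parts gives the general case. The same proof applies to $\Gamma^e/\beta^e$ on $B$, where $\Gamma=C\theta_B+dd^cv\geq0$.

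\subsection{Transport of the Base}

Consider cases (II) and (III), and put $T_0=\min(T,T')$. Choose $\eta$ with
\begin{equation}\label{eq:eta}
\rho/T_0\ll\eta\ll\min(a_*,\rho/T_2).
\end{equation}
Take a $2$-admissible $h$, pulled back from $\IP^e$ and divisible by the discriminant of $\varpi$. This is possible because the fibres over $\tau_1=0$ are reduced.

Over $\{\lambda_h<T_0/20\}$, the covering $\varpi$ is trivial in the variable $\tau_1$ for $|\tau_1|<e^{-T_0/10}$. This gives a holomorphic embedding $\chi$ of this part of $B$ into $B'$, commuting with $\varpi$. By Cauchy's estimates it changes each $\theta_p$ by $O(e^{-T_0/2})\varpi^*\omega_{FS}$. Since $a_1\lesssim\rho\ll a_*T_0$,
\begin{equation}\label{eq:chi}
\chi^*\theta_B'=(1+o(1))\theta_B .
\end{equation}
Given a fixed finite cover of $\CB$, we include in $\{h=0\}$ its branch locus away from $\tau_1=0$. We lift $\chi$ to the cover by continuation as $T_1$ runs from $T$ to $T'$.

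Couple $x\in X$ with $x'\in X'$ in the charts of Section~4.1. Keep fixed the barycentric coordinates in the simplices, the angles, and the point of the stratum. Up to a set of probability $o(1)$, this defines a coupling $\mathbf P$. It also defines a path from $x$ to $x'$ as $T_1$ varies.

\begin{lemma}\label{lem:couple}
With branches matched along this path, the following hold.
\begin{enumerate}
\item If $y$ is $C\theta_B$-psh on a fixed finite cover of $B$ and $|y|\lesssim\rho$, then $y(x)-y(\chi^{-1}x')=o_P(\rho)$.
\item If $g$ is a fixed nonzero algebraic function on $\CY$ over $\Bbbk$, then $T^{-1}\log|g(x)|-T'^{-1}\log|g(x')|=o_P(1)$, and both terms are $O_P(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The affine coordinates of $\IP^e$ have value zero for all weights on the first scale. Their leading terms in the variables of that scale are therefore constant along the path. So, off a set of small probability, the image of the path in $\IP^e$ has diameter at most $e^{-cT_0}$, with $c>0$. It lies in a ball of radius $e^{-CT_2}$ over which the covers are trivial.

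On this ball $y/\rho$ is bounded and uniformly quasi-psh. It differs from its mollification at scale $e^{-cT_0/2}$ by $e^{-c'T_0}$ in $L^1$. By Lemma~\ref{lem:good}(1) this error is $o_P(1)$ at both endpoints. The mollified values at the endpoints differ by $o(1)$.

(2) Off a set of small probability, the proof of \eqref{eq:trop} is uniform along the path. Apply it to the coefficients and discriminant of an equation for $g$. By the Newton polygon, $T_1^{-1}\log|g|$ stays within $o(1)$ of a finite set depending only on the barycentric coordinates. By continuity it stays near one element of this set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moves}(III)]
Given $u$ with $|u|\leq A\rho$, put
\[
v=\max\bigl((1-\varepsilon)u-\eta\lambda_h,\,-2A\rho\bigr).
\]
By \eqref{eq:eta}, it is $(1-\varepsilon/2)\theta$-psh and constant where $\lambda_h\geq T_0/40$. By \eqref{eq:concave} and \eqref{eq:cln}, $\CE(v)\geq\CE(u)-\varepsilon A\rho-o(\rho)$. Extend $u'=v\circ\chi^{-1}$ by the same constant. By \eqref{eq:chi} it is $\theta'$-psh, and $\CE'(u')=\CE(v)+o(\rho)$. Lemma~\ref{lem:couple}(1) now gives \eqref{eq:transfer}.
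\end{proof}

\subsection{Bergman Approximation}

Consider cases (I) and (II). Let $u$ be $\theta$-psh with $|u|\leq A\rho$. For a large fixed integer $k$, put $M=k/a$ and $u_k=(1-k_0/k)u$, where $k_0$ depends only on $n$. Let $\sigma^1,\sigma^2,\dots$ be an orthonormal basis, for $e^{-2Mu_k}\mu$, of the sections of
\[
kH+\sum_{p<m}\lceil(1-k_0/k)Ma_p\rceil H_p .
\]
Then
\begin{equation}\label{eq:berg}
u_k-\frac{C_0aT}k\leq\frac1{2M}\log\sum_l|\sigma^l|^2\leq u_k+o_P(\rho),
\end{equation}
where the first inequality holds everywhere and $C_0$ is independent of $k$.

For the first inequality, apply the extension theorem at a point cut out by $n$ hyperplanes, using the spare curvature $k_0\theta_m$ and the {\L}ojasiewicz bound $\mu\leq e^{CT}\theta_m^n$. The second is Markov's inequality, since the logarithm of the number of sections is $O(\log(ka_1/a))=o(M\rho)$.

Given expansions $h\sigma^l=\sum_j\sigma_j^ls_j$ in a frame with $|s_j|\leq1$, put
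\begin{equation}\label{eq:y}
y_j=\frac1{2M}\log\sum_l|\sigma_j^l|^2 .
\end{equation}
Since $a\ll a_*$, these functions are $(1-k_0/k+o(1))\theta_B$-psh.

\begin{proof}[Proof of Theorem~\ref{thm:moves}(I)]
Use the diagonal coupling, and the frame of Lemma~\ref{lem:good}(3) with $\kappa=1$. Put $v=\max(\max_jy_j,-2A\rho)$. It is $\theta_B$-psh, hence psh for both $\theta$ and $\theta'$. Since $aT\ll\rho$,
\[
u_k-\lambda_h/M-o(\rho)\leq v\leq u_k+o_P(\rho).
\]
Proposition~\ref{prop:diam} gives $|v|\lesssim\rho$. By \eqref{eq:concave} and \eqref{eq:cln}, $\CE(v)\geq\CE(u_k)-o(\rho)$.

By \eqref{eq:int}, only the terms with exactly $f$ factors $a\theta_m$ contribute to $\CE(v)$ up to $o(\rho)$. After integration along the fibres, their normalized sum is asymptotically independent of $a$. Thus $\CE'(v)=\CE(v)+o(\rho)$. Take $u'=v$, with $k$ large.
\end{proof}

\subsection{The Fibres}

Now consider case (II). Let $\IK=\Bbbk(\CB)$, and let $F$ be the generic fibre of $\CB_m\to\CB$. It is a Calabi--Yau manifold over $\IK$. The order of vanishing along $\tau_1=0$ is a divisorial valuation $w$ of $\IK$.

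A sequence of complex points is \emph{$v$-generic} if $-T^{-1}\log|g|\to v(g)$ along it for every nonzero $g$ in the function field. Its lifts to a finite Galois cover are, along a subsequence, generic for the extensions of $v$. The Galois group permutes these extensions transitively. A sequence $b\in B$ is $w$-generic if $\lambda_h(b)=o(T)$ for each $h$ in a countable set of $2$-admissible sections.

Choose a finite Galois extension $\IK'/\IK$ such that, at each extension $w'$ of $w$, the variety $F_{\IK'}$ has a log smooth model with reduced special fibre and geometrically irreducible strata. The conclusion of Theorem~\ref{thm:BL} is an open condition on the basis, since the skeleton is compact. By weak approximation, one basis $s_1,\dots,s_N$ of $H^0(F_{\IK'},kH)$ satisfies it for all $w'$.

Let $\widetilde B\to B$ be the corresponding cover. For $b\in\widetilde B$, let $\mu_b$ be the Calabi--Yau probability measure on the fibre $F_b$.

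\begin{lemma}\label{lem:indep}
Let $b\in\widetilde B$ be $w'$-generic. For every sequence of nonzero vectors $c\in\mathbb C^N$, we have, with respect to $\mu_b$,
\[
\log\max_j|c_js_j|\leq\log\Bigl|\sum_jc_js_j\Bigr|+o_P(T).
\]
\end{lemma}

\begin{proof}
We first claim that subsets of $F_b$ of measure $e^{-o(T)}$ contain, along a subsequence, subsets of measure $e^{-o(T)}$ whose points are uniformly $v$-generic for some $v\in\Sk(F)$.

By countability and the pigeonhole principle, this holds for some point $v$ of the Berkovich space of $F$. On an snc model, near the centre of $v$, write the volume form as $g\,d\log z\wedge dz'$. Here $g$ is a unit times a monomial in the boundary coordinates, with rational exponents. The coordinate map has bounded degree, so the volume of our subsets is at most $e^{-2Tv(g)+o(T)}$.

The number $v(g)$ is the weight of the retraction of $v$ to the dual complex. If $v_0$ is the minimal weight, the total volume is at least $e^{-2Tv_0-o(T)}$. To see this, take coordinates at the generic point of a component of minimal weight, and integrate over the region where their absolute values lie in $[1,2]$. Most of its points are generic for the Gauss valuation, and one lift is then generic for that component.

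Thus $v$ retracts into $\Sk(F)$ on every snc model. Hence $v\in\Sk(F)$, which proves the claim.

Suppose now that $|\sum c_js_j|\leq e^{-\delta T}\max|c_js_j|$ on sets of measure at least $\delta$. Pass to $v$-generic subsets $U$ as in the claim. Apply the claim again to $U^N\subset F_b^N$. We get tuples $(x_1,\dots,x_N)$ that are generic for a point of $\Sk(F^N)$ over $(v,\dots,v)$.

The product model is log smooth, and its strata are the products of the strata. So there is only one such point, the tensor product valuation. The products $s_{j_1}\otimes\dots\otimes s_{j_N}$ are valuatively independent for it. After trivializing $kH$ by $s_1$, we get
\[
|\det(s_j(x_l))|=e^{-T\sum_jv(s_j)+o(T)} .
\]
Cramer's rule gives $\max_j|c_j|e^{-Tv(s_j)}\leq e^{o(T)}\max_l|\sum_jc_js_j(x_l)|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fibre}
Take finitely many sections of $kH$ on $F_{\IK'}$. Let $\Theta$ be a continuous function of their logarithms $T^{-1}\log|s|\in[-\infty,\infty)$, taken modulo a common translation. Let $g_1,\dots,g_f$ and $g'_1,\dots,g'_f$ be ratios of these sections, such that $T^{-1}\log|g_i|$ and $T^{-1}\log|g'_i|$ are bounded on the support of $\Theta$. Along $w'$-generic sequences,
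\[
T^{-f}\int_{F_b}\Theta\,\bigwedge_id\log g_i\wedge\overline{\bigwedge_id\log g'_i}
\]
converges to a limit that is independent of the sequence and of $T\to\infty$. The convergence is uniform on compact families of $\Theta$.
\end{lemma}

\begin{proof}
We may assume that $g=(g_i)$ is generically finite. Push the integral forward by $g$. It becomes an integral over a box in $(\mathbb C^*)^f$, with logarithmic sides $O(T)$, against $T^{-f}$ times Haar measure. The integrand is the sum over the sheets of $\Theta\overline J$, where $J=\bigwedge d\log g'_i/\bigwedge d\log g_i$. It is bounded in $L^2$, because $g'$ has bounded degree.

With probability tending to one, a point of the box together with $b$ is generic for a Gauss valuation with rationally independent radii. At any extension of this valuation, a power of $g_i'$ equals a monomial in $g$, times an element algebraic over $\IK'$, times a factor $1+o(1)$. Logarithmic differentiation does not lower the valuation. Hence $J$ tends to the determinant of the rational exponents, and $\Theta$ tends to its value at the extension.

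The sum over the sheets is a sum over a Galois orbit of extensions, so its limit depends only on $w'$ and the radii. The $L^2$ bound lets us integrate this limit over the radii. The total masses are bounded, which gives the uniformity in $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moves}(II)]
Rescale so that $aT=a'T'=1$. Let $u$ be $\theta$-psh with $|u|\leq A$, where $A\geq1$. There are three steps.

\smallskip\noindent1.
After clearing denominators, the basis above consists of sections of $kH+CH_{m-1}$ with $|s_j|\leq1$. Expand $h\sigma^l$ in it, and define $y_j$ on $\widetilde B$ by \eqref{eq:y}. We may take $h$ to be $2$-admissible and as in Section~5.1, since powers of $\tau_1$ are constant on $X$. Do the same for all Galois conjugates of the basis, and let $j$ run over the combined list. Put
\[
\zeta_j=\frac{\log|s_j|}{kT}.
\]

The conditional measures of $\mu$ are the $\mu_b$. By \eqref{eq:berg} and Lemmas~\ref{lem:good}(2) and~\ref{lem:indep},
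\[
u_k-\frac{C_0}k-\frac{\lambda_h}M-o(1)\leq\max_j(y_j+\zeta_j)\leq u_k+o_P(1).
\]
For the upper bound we apply Lemma~\ref{lem:indep}, for each $j$ and $b$, to the index $l$ that maximizes $|\sigma^l_j(b)|$. Since $\zeta_j=O_P(1)$, Proposition~\ref{prop:diam} bounds $\max_jy_j$ from above.

Let $\Psi$ denote the symmetric regularized maximum with error at most $\varepsilon$. Put $\tilde y_j=\Psi(y_j-\eta\lambda_h,-2A)$. These functions are smooth, bounded and $(1-k_0/2k)\theta_B$-psh. They equal $-2A$ where $\lambda_h\geq T_0/40$.

Add to the list of the $s_j$ the monomials in the projective coordinates, with $\tilde y_j=-2A$. Then $\max\zeta_j=o(1)$ everywhere. Define
\[
v=\Psi\bigl((\tilde y_j+\zeta_j)_j\bigr),\qquad
u'=\Psi\bigl((\tilde y_j\circ\chi^{-1}+\zeta'_j)_j\bigr),\qquad
\zeta_j'=\frac{\log|s_j|}{kT'},
\]
where $\tilde y_j\circ\chi^{-1}$ is extended by $-2A$.

Both functions are Galois invariant and bounded. They descend to a $\theta$-psh function on $X$ and, by \eqref{eq:chi}, a $\theta'$-psh function on $X'$. By \eqref{eq:concave}, \eqref{eq:cln} and \eqref{eq:eta},
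\[
\CE(v)\geq\CE(u)-(C_0+k_0A)/k-o(1).
\]
Lemma~\ref{lem:couple} gives $u'=v+o_P(1)\leq u+k_0A/k+2\varepsilon+o_P(1)$. It remains to show that $\CE'(u')=\CE(v)+O(\varepsilon)+o(1)$.

\smallskip\noindent2.
Define $v_0$ and $u'_0$ by the same formulas with all $\tilde y_j=-2A$. They are within $\varepsilon+o(1)$ of $-2A$. So it suffices to compare
\begin{equation}\label{eq:diff}
\CE(v)-\CE(v_0)=\frac1{(n+1)\alpha^n}\sum_i\int(v-v_0)\,\theta_v^i\wedge\theta_{v_0}^{n-i}
\end{equation}
with its counterpart on $X'$. The integrand is supported over the domain of $\chi$.

Put $\xi_{jl}=\tilde y_j-\tilde y_l+\zeta_j-\zeta_l$. Since $\sum_j\Psi_j=1$,
\[
\theta_v=\sum_j\Psi_j\Bigl(\theta_B-\frac CM\theta_{m-1}+dd^c\tilde y_j\Bigr)
-\frac12\sum_{j,l}\Psi_{jl}\,d\xi_{jl}\wedge d^c\xi_{jl},
\]
and similarly for $v_0$. Expand \eqref{eq:diff} on the cover. Each term is a product of four factors: a bounded function of $\tilde y$ and the differences $\zeta_j-\zeta_l$, a form from $\widetilde B$, a product of $i$ forms $\partial(\zeta_j-\zeta_l)$, and a product of $i'$ forms $\bar\partial(\zeta_j-\zeta_l)$. By degree, $i,i'\geq f$. The differentiated $\zeta_j$ are bounded on the support of the term.

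Up to constants, the base $(1,1)$-forms and the forms $d\tilde y_j\wedge d^c\tilde y_j$ are dominated by
\[
\Gamma=C\theta_B+dd^c\sum_j(\tilde y_j+C')^2 .
\]
On the support, $d(\zeta_j-\zeta_l)\wedge d^c(\zeta_j-\zeta_l)$ is dominated by the positive current
\[
Z=a\theta_m+\frac CM\theta_{m-1}+dd^c\log\sum_je^{\zeta_j}.
\]
By Cauchy--Schwarz, the term has mass at most
\[
C\bigl([\Gamma]^{n-i}[Z]^i\bigr)^{1/2}\bigl([\Gamma]^{n-i'}[Z]^{i'}\bigr)^{1/2}.
\]
By \eqref{eq:int}, this is $o(\alpha^n)$ unless $i=i'=f$.

\smallskip\noindent3.
We have $\alpha^n=(1+o(1))\binom nfT^{-f}\beta^eH^f$. So each remaining term is, up to a fixed constant and $o(1)$, of the form
\[
\frac1{\beta^e}\int_{\widetilde B}I(b)\,\gamma .
\]
Here $\gamma$ is an $(e,e)$-form with $|\gamma|\leq C\Gamma^e$. The function $I(b)$ is a fibre integral as in Lemma~\ref{lem:fibre}, with $\Theta$ depending on the bounded vector $\tilde y(b)$. It is uniformly bounded.

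The corresponding term on $X'$ has $\chi^*\gamma'=\gamma+o(\Gamma^e)$, by \eqref{eq:chi}. By \eqref{eq:cln}, each $2$-admissible section has $\lambda_h=o(T_0)$ in probability for the normalized measure $\Gamma^e$. A diagonal argument gives sets of probability tending to one on which this holds for each section in our countable set.

Along a subsequence, any sequence of points $b$ in these sets is $w'$-generic for some $w'$. The points $\chi(b)$ are then generic, at scale $T'$, for the same $w'$. Indeed, genericity over $w$ persists along the path, and $w$ has finitely many extensions. Lemma~\ref{lem:fibre} gives $I-I'\circ\chi\to0$ uniformly on these sets. So the two versions of \eqref{eq:diff} differ by $o(1)$. Taking $k$ large and $\varepsilon$ small proves \eqref{eq:transfer}.
\end{proof}

\subsection{Continuity at the Boundary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The diameter statement follows from Propositions~\ref{prop:uniform} and~\ref{prop:diam}. Since $\FM$ is compact, the extension exists once we show that two sequences with the same limit in $\overline\CM$ are asymptotic. Call such sequences \emph{matched}.

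Put $\pi=\min_jb_j\cdot\max_i\ell_i$. Call two sequences \emph{critically matched} if:
\begin{itemize}
\item $s$, $b_j/b_{j'}$ and $\ell_i/\ell_{i'}$ have the same limits along both;
\item $\pi\asymp R^2$ along both;
\item $\pi/(b_j\ell_i)$ has the same limit along both whenever $b_j\gg\min b$ and $\ell_i\ll\max\ell$.
\end{itemize}

We prove by induction on $m+q$ that both kinds of pairs are asymptotic. For $m=1$ and $q=0$ this is continuity on $\CM$. By Proposition~\ref{prop:uniform} and Section~3.2, we may assume that the two sequences are standard with the same fixed data.

In each case below we modify both sequences by the same rule, depending on a constant $\Lambda$. If $\Lambda\to\infty$ along the sequence, Theorem~\ref{thm:moves} applies. By a diagonal argument, the upper limit of the distance between a sequence and its modification therefore tends to zero as the constant $\Lambda$ tends to infinity. So it suffices to treat the modified pair for each fixed $\Lambda$.

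\smallskip\noindent\textbf{Critically matched pairs.}
Here $aT\asymp\rho\gtrsim a_1$, so $q\geq1$ outside the base case. Let $\gamma=\lim aT/(a_{m-1}T_2)$, with $\gamma=0$ if $m=1$. Use (II), so that $a'T'=aT$, with
\[
a'=a_{m-1}/\Lambda\ \text{ if }\gamma=\infty,\qquad T'=\Lambda T_2\ \text{ if }\gamma<\infty .
\]
The new pair has fewer levels or fewer scales. The product $aT$ and the order of $R$ are unchanged. The ratios in the third condition are among the previous ones, up to common constant factors. Hence the new pair is critically matched, and the induction hypothesis applies.

\smallskip\noindent\textbf{Matched pairs.}
The ratio $aT/\rho$ has the same limit along both sequences. If it is finite and positive, the pair is critically matched.

If it is zero, then $m\geq2$. Use (I), with
\[
a'=a_{m-1}/\Lambda\ \text{ if }a_{m-1}T\lesssim\rho,\qquad a'=\rho/(\Lambda T)\ \text{ otherwise}.
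\]
If it is infinite, then $q\geq1$. Use (III), with
\[
T'=\Lambda T_2\ \text{ if }aT_2\gtrsim\rho,\qquad T'=\Lambda\rho/a\ \text{ otherwise}.
\]
In both displays, the first alternative gives a matched pair with smaller $m+q$. The second gives a critically matched pair with the same $m+q$, which we have just treated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
After a ramified base change the family is semistable, and $\ell_1$ is a constant multiple of $\log|t|^{-1}$ up to a bounded term. The limits of all ratios among $1,\ell_1,\varepsilon,\varepsilon\ell_1$ depend only on $c$, and continuously so. They define a path in $\overline\CM$, to which we apply $\overline\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
After shrinking and a finite base change, the generators of the cone extend to relatively semiample bundles $L_j$. Their sum is ample, because the cone contains an ample class.

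Since $h^{2,0}=0$, the K\"ahler and ample cones agree. On a very general fibre, every K\"ahler class is therefore equivalent under an automorphism to a class in the closed cone spanned by the $L_j$. Its metric lies in the closure of $\Phi(\CM)$.

A K\"ahler class on any other member stays K\"ahler on nearby members, and the Ricci-flat metric varies continuously. So $\Phi(\CM)$ is dense in the space of all the metrics, and its closure is $\overline\Phi(\overline\CM)$.
\end{proof}

\end{document}
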